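\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\id}{\operatorname{id}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gram}{\operatorname{Gram}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem*{thm*}{Theorem \thesubsection}
\newtheorem*{lemma*}{Lemma \thesubsection}
\newtheorem*{prop*}{Proposition \thesubsection}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition \thesubsection}
\theoremstyle{remark}
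\newtheorem*{remark*}{Remark \thesubsection}

\begin{document}

\title[Rigidity of Zoll connections]{Rigidity of Zoll connections on the
complex, quaternionic and Cayley projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be $\C P^n$ or $\mathbb HP^n$ with $n\geq 2$, or the Cayley plane.
We prove that a Zoll connection on $M$ which is close to the Levi--Civita
connection of the symmetric metric has, up to a diffeomorphism, the same
unparametrized geodesics. The connection is not assumed to preserve any
structure. It follows that every deformation of the standard geodesics
through Zoll connections, however long, is trivial. The linearized problem
is solved by writing the complex geodesics as a quotient of a complete
intersection attached to the Hopf fibration. A microlocal estimate then
gives the nonlinear result.
\end{abstract}

\maketitle

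\section{Introduction}\label{1}

In \cite{CS}, A.~\v Cap and T.~Sala\v c pass from a contact manifold to its
quotient by a transversal infinitesimal automorphism, the model case being
the Hopf fibration $S^{2n+1}\to\C P^n$. Their aim was to explain the
complexes which M.~Eastwood and H.~Goldschmidt had used in \cite{EG}. There
it is shown that a symmetric tensor field on $\C P^n$, $n\geq2$, with
vanishing integrals over all geodesics is a symmetrized covariant
derivative. Behind this lies a nonlinear question: to what extent is a
projective space determined by the fact that its geodesics are closed? For
Riemannian metrics, the linearized problem was solved by R.~Michel \cite{Mi}
for $\R P^n$ and by C.~Tsukamoto \cite{Ts} for the other projective spaces,
and K.~Kiyohara \cite{Ki} proved local rigidity. The recent preprint
\cite{OA} on the Blaschke conjecture gives a global result, under the
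stronger assumption that the injectivity radius equals the diameter. On
spheres, rigidity fails, see \cite{Besse}.

However, closedness of geodesics does not refer to a metric. It is a
property of the projective structure of a linear connection, that is, of its
unparametrized geodesics. In this generality it was studied by C.~LeBrun and
L.~Mason \cite{LM}, who proved that Zoll projective structures on $\R P^2$
are standard, while those on $S^2$ form an infinite dimensional family. The
Hopf fibration suggests the same point of view, since the geodesics of
$\C P^n$ are the images of the Legendrian great circles, which form the flat
contact projective structure of \cite{Fox}. Metrics account for a very small
part of all projective structures. In dimension $m$ they depend on
$m(m+1)/2$ functions, as opposed to $m^2(m+1)/2-m$. Moreover, a general
connection provides neither a length functional nor a symplectic form on its
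space of geodesics, so the Riemannian results do not apply to it.

This article settles the deformation problem for arbitrary connections. Let
$M$ be $\C P^n$ or $\mathbb HP^n$ with $n\geq2$, or the Cayley plane
$\mathbb OP^2$. Call a projective structure on $M$ \textit{standard} if it
is the pullback of the one of the symmetric metric by a diffeomorphism. Our
main result, proved as Theorems \ref{3.2} and \ref{3.3}, is that \textit{the
standard structures form an open and closed subset of the space of all Zoll
projective structures on $M$}. As far as we know, even the infinitesimal
version is new for these spaces. We do not decide whether there are Zoll
structures which cannot be deformed to a standard one.

In Section \ref{2} we determine the kernel of the linearized closing
condition, which is a ray transform with values in Jacobi fields. An element
of the kernel has a potential which, after complexification, has poles along
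the null directions. We remove these poles one order at a time. The
obstructions live on the space of complex geodesics, and they vanish because
this space is a quotient of a complete intersection. Complex geodesics are
also the main tool of \cite{LM}, and the depth argument we use is modelled on
M.~Schlessinger's work \cite{Sch}. The Cayley plane is treated by restricting
to totally geodesic submanifolds, a method going back to \cite{Mi,Ts}, see
also \cite{GG}.

Section \ref{3} deals with the nonlinear problem. As in \cite{Ki}, we play a
linear estimate against a quadratic error, using the interpolation argument
of \cite{CDS}. The estimate is obtained by discarding the conjugate
directions microlocally, in the spirit of \cite{SU}.

\section{Infinitesimal deformations}\label{2}

Throughout, $M$ is one of the spaces listed above and $m=\dim M$.

\subsection{Zoll structures and a ray transform}\label{2.1}
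Let $g$ be the symmetric metric with sectional curvatures in $[1,4]$, with
Levi--Civita connection $\nabla$ and curvature $R$. Its geodesics are simple
and closed of length $\pi$. For a unit vector $v$, the operator $w\mapsto
R(w,v)v$ splits $v^\perp$ into two non--zero eigenspaces $E_1(v)$ and
$E_4(v)$, with eigenvalues $1$ and $4$. For unit vectors, $w\in E_\lambda(v)$
is equivalent to $v\in E_\lambda(w)$. The identity component $G$ of the
isometry group is transitive on the unit tangent bundle $SM$. The geodesic
vector field $\cX$ generates a free circle action on $SM$, whose quotient $N$
is the manifold of oriented geodesics. The tangent space of $N$ at $c$
consists of the normal Jacobi fields along $c$, all of which are
$\pi$--periodic. See \cite{Besse} for these facts.

Torsion does not affect geodesics, so we consider connections $\nabla+\Ga$,
where $\Ga$ is a section of $S^2T^*M\otimes TM$. Two of them have the same
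unparametrized geodesics if and only if their difference is \textit{pure
trace}, i.e.~of the form $(v,v)\mapsto\al(v)v$ for a one--form $\al$. Thus
projective structures correspond to sections of the trace--free subbundle
$\cE\subset S^2T^*M\otimes TM$, and we give them the $C^\infty$--topology. A
subscript $0$ denotes the trace--free part, and $\perp$ denotes the component
orthogonal to the unit vector under consideration.

\begin{definition*}
A projective structure is \textit{Zoll} if the lifts of its oriented
geodesics to $SM$ are the fibers of a smooth circle bundle.
\end{definition*}

This notion is invariant under diffeomorphisms, since $SM$ can be viewed as
the bundle of rays in $TM$. For a section $\Ga$ of $\cE$, a geodesic $c\in N$
and a normal Jacobi field $Y$ along $c$, put
$$
(I\Ga)(c)(Y):=\int_0^\pi g\big(\Ga(\dot c,\dot c),Y\big)\,dt .
$$
This defines a section $I\Ga$ of $T^*N$. The deformation induced by a vector
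field $X$ is $LX:=(\mathcal L_X\nabla)_0$, where
$$
(\mathcal L_X\nabla)(v,v)=\nabla^2_{v,v}X+R(X,v)v .
$$
Two integrations by parts give $I\circ L=0$. The symbol
$X\mapsto(\xi\otimes\xi\otimes X)_0$ of $L$ is injective for $\xi\neq0$, so
$L$ has closed range in the space of smooth sections. The goal of this
section is to show that this range is the whole kernel of $I$.

\subsection{Complex geodesics as a quotient}\label{2.2}
Until the end of \ref{2.4}, let $M=\K P^n$, where $\K$ is $\C$ or $\mathbb
H$. On $V=\K^{n+1}$, decompose the Hermitian form into its real and imaginary
parts,
$$
\textstyle (x,y)=\sum\bar x_iy_i=\langle x,y\rangle+\Om(x,y).
$$
Here $\Om$ has values in the Lie algebra $\fs=\operatorname{Im}\K$ of the
group $S$ of unit scalars, which acts on $V$ from the right. The geodesics of
$M$ are the images of the real two--planes in $V$ on which $\Om$ vanishes.

We now complexify all these real objects, keeping the same letters. So $S$
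becomes $\C^*$ or $SL(2,\C)$, and $\langle\ ,\ \rangle$ and $\Om$ become
complex bilinear. The group $H:=S\times GL(2,\C)$ acts on the space
$U:=V\oplus V$ of pairs $u=(x,p)$, the second factor by forming linear
combinations of $x$ and $p$. Let $\Gram(u)$ be the Gram matrix of $u$ with
respect to $\langle\ ,\ \rangle$, let $q:=\det\Gram$, and put
$$
Z:=\{(x,p)\in U:\Om(x,p)=0\}.
$$
We denote by $Z^\circ\subset Z$ the open set on which the Lie algebra $\fh$
of $H$ has trivial stabilizer. Finally, let $Z_*\subset Z$ be the set on
which $\langle x,x\rangle\neq0$ and $p\notin\C x$.

\begin{lemma*}
(1) $Z^\circ$ is smooth, and $\Gram:Z^\circ\to\C^3$ is a submersion.

(2) $Z$ is a complete intersection, and $Z\setminus Z^\circ$ has codimension
at least $4$ in $Z$.

(3) We have $H\cdot Z_*=\{u\in Z^\circ:\Gram(u)\neq0\}$.
\end{lemma*}
\begin{proof}
(1) The components of $\Om$ are the functions $\langle xa,p\rangle$ for
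$a\in\fs$. The differential of
$$
\langle xa,p\rangle+c_1\langle x,x\rangle+2c_2\langle x,p\rangle
+c_3\langle p,p\rangle
$$
vanishes if and only if $xa+2c_2x+2c_3p=0$ and $pa-2c_1x-2c_2p=0$. This says
that the corresponding element of $\fs\oplus\mathfrak{sl}(2,\C)$ annihilates
$u$. Hence $(\Om,\Gram)$ is a submersion at each point of $Z^\circ$.

(2) Suppose that $u\in Z$ is annihilated by a non--zero element $(a,b)\in\fh$.

For $\K=\C$ we have $V=E\oplus E^*$ with $\dim E=n+1$, and $S$ acts with
weights $\pm1$. View $u$ as a pair of linear maps $u_\pm$ from $\C^2$ to $E$
and $E^*$. Then $u_\pm\circ(b\pm a)=0$. If both $b+a$ and $b-a$ are
non--zero, both maps have rank at most one. Such pairs form an irreducible
variety of dimension $2n+4$ on which $\Om$ does not vanish identically. If
one of $b\pm a$ is zero, the other is invertible, so one of $u_\pm$ vanishes.
Hence $\dim(Z\setminus Z^\circ)\leq 2n+3$, while $\dim U-\dim\fs=4n+3$.

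For $\K=\mathbb H$ we have $V=E\otimes\C^2$ with $\dim E=2n+2$. View $u$ as a
linear map $\C^2\otimes\C^2\to E$, which then vanishes on the image of
$a\otimes1+1\otimes b$. The kernel of this non--zero operator is the space of
intertwiners between two $2\times 2$--matrices which are not the same scalar,
so it has dimension at most two. Thus $u$ has rank at most two, and
$\dim(Z\setminus Z^\circ)\leq4n+8$, while $\dim U-\dim\fs=8n+5$.

For $n\geq2$ the difference is at least $4$ in both cases. Together with (1),
this proves (2).

(3) Let $(x,p)\in Z_*$ and suppose that $xa+\al x+\beta p=0$ and $pa+\gamma
x+\delta p=0$ with $a\in\fs$. Applying $\Om(x,\ \cdot\ )$ to the first
equation gives $\langle x,x\rangle a=0$. So $a=0$, and the other coefficients
vanish since $x$ and $p$ are independent. Hence $Z_*\subset Z^\circ$.
Conversely, a point of $Z^\circ$ is a pair of independent vectors, and if its
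Gram matrix is non--zero, their span contains a non--null vector.
\end{proof}

The affine variety $M_\C:=\{x\in V:\langle x,x\rangle=1\}/S$ is the
complexification of the homogeneous space $M$. Its tangent vectors at the
class of $x$ are represented by the $p$ with $(x,p)=0$. Let $B\subset
GL(2,\C)$ be the group of transformations $(x,p)\mapsto(\al x,\gamma x+\delta
p)$. Then $Z_*/(S\times B)$ is the projectivized tangent bundle $\mathbb
P:=\mathbb P(TM_\C)$, and the equation $q=0$ describes the null directions.

The Lie algebra $\fh$ is spanned by that of $S\times B$ together with the
vector field $f:=p\cdot\partial_x$. On the set where $\langle x,x\rangle=1$
and $(x,p)=0$, the geodesic spray is given by $p\cdot\partial_x-q\,
x\cdot\partial_p$. Therefore $f$ projects to the line subbundle $\cF\subset
T\mathbb P$ tangent to the complex geodesics. Consequently, the pullback of
$\cQ:=T\mathbb P/\cF$ to $Z_*$ is the restriction of the $H$--equivariant
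vector bundle
$$
\cT:=TZ^\circ/(\cO\otimes\fh)
$$
on $Z^\circ$. Under this identification, the Lie derivative along $f$
corresponds to the Bott connection $D:\cQ\to\cF^*\otimes\cQ$, which is induced
by the Lie bracket.

\subsection{Extension from the null geodesics}\label{2.3}
Let $\Delta^\circ\subset Z^\circ$ and $\Delta_*\subset Z_*$ be the divisors
defined by $q=0$. By Lemma \ref{2.2}, $\Delta^\circ$ is the preimage of a
quadratic cone in $\C^3$ under a submersion, so it is reduced and normal. We
say that a section of $\cT$ has \textit{weight $j$} if it is $S$--invariant
and transforms under $GL(2,\C)$ by the character $\det^j$. Multiplication by
$q$ raises the weight by two. On $Z_*$, the same terminology refers to the
action of $S\times B$. Sections are algebraic in this subsection.

\begin{prop*}
Let $j\geq2$, and let $\si$ be a section of $\cT$ over $\Delta_*$ of weight
$j$ such that $\mathcal L_f\si=0$. Then $\si$ is the restriction of a section
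of weight $j$ over $Z^\circ$.
\end{prop*}
\begin{proof}
For $u\in\Delta_*$, the set of all $h\in H$ with $hu\in Z_*$ is Zariski open
and hence connected. By assumption, the map
$h\mapsto\det(h)^{-j}h_*^{-1}\si(hu)$ on this set has vanishing derivative,
so it is constant. Hence $\si$ extends to a section of weight $j$ over
$H\cdot\Delta_*$. By Lemma \ref{2.2}, the complement of this set in
$\Delta^\circ$ is $\Gram^{-1}(0)$, which has codimension two in
$\Delta^\circ$. By normality, $\si$ extends to $\Delta^\circ$.

Now consider the exact sequence
$$
0\to\cT\overset{q}{\longrightarrow}\cT\to\cT|_{\Delta^\circ}\to0 .
$$
The obstruction to extending $\si$ to $Z^\circ$ is an element of weight $j-2$
in $H^1(Z^\circ,\cT)$. If it vanishes, there is an extension of weight $j$,
because $H$ is reductive.

Since $Z$ is a complete intersection, it is Cohen--Macaulay. So the local
cohomology of $\cO$ with support in $Z\setminus Z^\circ$ vanishes in degrees
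less than $4$, see \cite{Ha}. As $Z$ is affine, this means that
$$
H^0(Z^\circ,\cO)=\C[Z],\qquad H^1(Z^\circ,\cO)=H^2(Z^\circ,\cO)=0 .
$$
The two exact sequences
\begin{gather*}
0\to\cO\otimes\fh\to TZ^\circ\to\cT\to0,\\
0\to TZ^\circ\to\cO\otimes U\overset{d\Om}{\longrightarrow}\cO\otimes\fs\to0
\end{gather*}
then identify $H^1(Z^\circ,\cT)$ with the cokernel of $d\Om:\C[Z]\otimes
U\to\C[Z]\otimes\fs$. A class of weight $j-2$ is therefore represented by an
$S$--equivariant polynomial map $U\to\fs$ which is homogeneous of degree
$2(j-2)+2>0$.

We claim that such a map is a linear combination of equivariant quadratic
maps, with invariant polynomials as coefficients. For $S=\C^*$ this is
obvious, since the weights on $U$ are $\pm1$. For $S=SL(2,\C)$ we have
$\fs\cong S^2\C^2$, and $U$ is a sum of copies of $\C^2$. So the map can be
viewed as an invariant of several vectors which is quadratic in one
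additional vector. By the first fundamental theorem \cite{Weyl}, it is a
polynomial in $2\times2$--determinants, and the claim follows.

It remains to see that each equivariant quadratic map is of the form
$u\mapsto d\Om_u(Au)$ for some $A\in\End(U)$. For $S=\C^*$, we have $U=W\oplus
W^*$, the map $\Om$ is the duality pairing, and invariant quadratic forms are
just pairings between $W$ and $W^*$. For $S=SL(2,\C)$, we have
$U=W\otimes\C^2$, and equivariant quadratic maps to $S^2\C^2$ correspond to
symmetric bilinear forms on $W$. The form corresponding to $\Om$ is
non--degenerate, since $\Om$ is the moment map for the standard symplectic
form on $V\oplus V$. In both cases, a suitable endomorphism of $W$ gives the
required $A$. Hence the obstruction vanishes.
\end{proof}

\subsection{The kernel of the ray transform}\label{2.4}
We can now remove the poles of a potential.

\begin{thm*}
Let $M$ be $\C P^n$ or $\mathbb HP^n$ with $n\geq2$. If a smooth section
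$\Ga$ of $\cE$ satisfies $I\Ga=0$, then $\Ga=LX$ for a smooth vector field
$X$.
\end{thm*}
\begin{proof}
The kernel of $I$ is closed and $G$--invariant, so the $G$--finite elements
are dense in it. Since $L$ has closed range, we may assume that $\Ga$ is
$G$--finite. Recall that $G$--finite sections of a homogeneous vector bundle
extend to algebraic sections over the complexified homogeneous space. In
particular, $\Ga$ extends to $M_\C$. Sending the spray at $v$ to the vertical
vector $\Ga(v,v)$, we obtain an algebraic section $\Ga^{\mathrm v}$ of
$\cF^*\otimes\cQ$ which is defined on all of $\mathbb P$.

Since $I\Ga=0$, the Fredholm alternative shows that along each geodesic the
equation
\begin{equation}\label{jac}
W''+R(W,\dot c)\dot c=\Ga(\dot c,\dot c)^\perp
\end{equation}
has a unique periodic normal solution which is $L^2$--orthogonal to all
Jacobi fields. These solutions define a smooth section $v\mapsto W(v)\in
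v^\perp$ over $SM$. By uniqueness, $W(-v)=W(v)$, and $W$ depends linearly and
equivariantly on $\Ga$. So $W$ is $G$--finite.

The horizontal and vertical components identify $T(SM)/\R\cX$ with
$v^\perp\oplus v^\perp$, and
\begin{equation}\label{bott}
\mathcal L_\cX(a,b)=\big(\nabla_\cX a-b,\ \nabla_\cX b+R(a,v)v\big).
\end{equation}
The section $s:=(W,\nabla_\cX W)$ is $G$--finite and invariant under
$v\mapsto-v$. The complexification of $SM$ is the set $\{g(v,v)=1\}\subset
TM_\C$, and its quotient by $\pm1$ is the set of non--null directions in
$\mathbb P$. Hence $s$ extends to an algebraic section of $\cQ$ over that
set. By \eqref{jac} and \eqref{bott}, it satisfies $Ds=\Ga^{\mathrm v}$.

Pull $s$ back to $Z_*$, and choose $k\geq0$ such that $q^ks$ is regular
there. Suppose that $k\geq1$. We have $\mathcal L_f(q^ks)=q^k\mathcal L_fs$,
and $\mathcal L_fs$ is regular because $\Ga^{\mathrm v}$ is. Thus the
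restriction $\si$ of $q^ks$ to $\Delta_*$ satisfies $\mathcal L_f\si=0$, and
it has weight $2k$. Let $\tilde\si$ be an extension as in Proposition
\ref{2.3}. Then $\tilde\si/q^k$ is $H$--invariant, so it descends to a
rational section of $\cQ$ annihilated by $D$. Therefore $s-\tilde\si/q^k$
again solves $Ds=\Ga^{\mathrm v}$, and since $\Delta_*$ is reduced, it has a
pole of order at most $k-1$. By induction, we find a solution $s$ which is
regular on all of $\mathbb P$.

The horizontal component of this solution restricts, on each fiber $\mathbb
P(T_xM_\C)$, to a section of $(T_xM_\C\otimes\cO)/\cO(-1)$. Every such
section comes from a unique vector in $T_xM_\C$. So there is a complex vector
field $X$ on $M$ such that the first component of $s$ on $SM$ is $X^\perp$.
By \eqref{bott}, the field $W=X^\perp$ solves \eqref{jac}. This says that
$\Ga-\mathcal L_X\nabla$ is pure trace, and we can replace $X$ by its real
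part.
\end{proof}

\begin{remark*}
For $\C P^1=S^2$ the statement is false by \cite{LM}. The step of the proof
which fails is the codimension bound in part (2) of Lemma \ref{2.2}.
\end{remark*}

\subsection{The Cayley plane}\label{2.5}
There is no Hopf fibration over $\mathbb OP^2$, but there are many totally
geodesic copies $\Sigma$ of $\mathbb HP^2$. Identify a tangent space with
$\mathbb O^2$. For each quaternion subalgebra $A\subset\mathbb O$, the
subspace $A^2$ is tangent to such a $\Sigma$. For $v=(1,0)$ we have
$E_4(v)=\operatorname{Im}\mathbb O\oplus0$ and $E_1(v)=0\oplus\mathbb O$.
The isotropy group can move any unit vectors $v$ and $w\in E_1(v)$ to $(1,0)$
and $(0,1)$, and any two octonions lie in a quaternion subalgebra. This shows:

\smallskip
\noindent$(*)$\quad A unit vector $v$, a unit vector in $E_1(v)$, and any two
further vectors from $E_1(v)\cup E_4(v)$ are tangent to a common $\Sigma$. In
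particular, any two vectors at a point are tangent to a common $\Sigma$.
\smallskip

We also need Tsukamoto's theorem \cite{Ts}: if a symmetric two--tensor $h$ on
$\mathbb OP^2$ has zero integral over every geodesic, then $h=\mathcal L_Xg$
for some vector field $X$.

\begin{thm*}
On $\mathbb OP^2$, the kernel of $I$ also equals the range of $L$.
\end{thm*}
\begin{proof}
For orthonormal vectors $v,w$, put
$$
\ka_\Ga(v,w):=g\big((\nabla_w\Ga)(v,v)-(\nabla_v\Ga)(w,v),\,w\big).
$$
This is $g(\dot R(w,v)v,w)$, where $\dot R$ is the variation of the curvature
caused by $\Ga$. If $\Ga$ is pure trace, then $\ka_\Ga(v,w)$ does not depend
on $w$. If $\Ga=\mathcal L_X\nabla$, then $\dot R=\mathcal L_XR$. For $w\in
E_\lambda(v)$, we use $\nabla R=0$, $R(w,v)v=\lambda w$ and $R(v,w)w=\lambda
v$ to obtain
$$
\ka_\Ga(v,w)=2\lambda\,g(\nabla_vX,v)=\lambda\,(\mathcal L_Xg)(v,v).
$$
These computations are valid on $\Sigma$ as well. Moreover, if $v$ and $w$
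are tangent to $\Sigma$, then $\ka_\Ga(v,w)$ only depends on the tangential
part $\Ga^\Sigma$ of $\Ga$.

Now let $I\Ga=0$. Jacobi fields of $\Sigma$ are Jacobi fields of $M$. So by
Theorem \ref{2.4}, there is a vector field $X_\Sigma$ on $\Sigma$ such that
$\Ga^\Sigma-\mathcal L_{X_\Sigma}\nabla$ is pure trace. For unit vectors $v$,
$u\in E_4(v)$ and $w\in E_1(v)$ tangent to $\Sigma$, it follows that
$$
\tfrac13\big(\ka_\Ga(v,u)-\ka_\Ga(v,w)\big)=(\mathcal L_{X_\Sigma}g)(v,v).
$$
By $(*)$, the left hand side is independent of $u$ and of $w$. It thus
defines a smooth function on $SM$, which we extend to a function $h$ on $TM$
that is homogeneous of degree two. On each $T\Sigma$, this function is the
quadratic form $\mathcal L_{X_\Sigma}g$. By $(*)$ again, $h$ satisfies the
parallelogram law, so it is a symmetric two--tensor. Every geodesic lies in
some $\Sigma$, so $h$ has zero integral over it. Hence $h=\mathcal L_Xg$ for
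a vector field $X$ on $M$.

We have
$$
2g\big((\mathcal L_X\nabla)(v,v),w\big)=2(\nabla_vh)(v,w)-(\nabla_wh)(v,v).
$$
For $v,w$ tangent to $\Sigma$, this only involves the restriction of $h$ to
$\Sigma$. So the tangential part of $\mathcal L_X\nabla$ is $\mathcal
L_{X_\Sigma}\nabla$. Any two orthogonal vectors $v,w$ are tangent to some
$\Sigma$, and hence $g((\Ga-\mathcal L_X\nabla)(v,v),w)=0$. Thus $\Ga=LX$.
\end{proof}

\section{Rigidity of the standard projective structure}\label{3}

From now on $M$ is again any of the spaces from the introduction. We write
$\|\ \|_s$ for the Sobolev norm of order $s$, and $C$ for constants which
depend only on $M$ and on the norms involved.

\subsection{A stability estimate}\label{3.1}
The transform $I$ is not elliptic transversally to the range of $L$, because
its principal symbol does not see the derivatives of the Jacobi fields. We
therefore enlarge it. For a section $F=(\Ga,A)$ of $\cE\oplus\End_0(TM)$, put
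$$
(\tilde IF)(c)(Y):=\int_0^\pi\Big(g\big(\Ga(\dot c,\dot c),Y\big)
+g\big(A\dot c,Y'\big)\Big)dt .
$$
For a section $(K,X)$ of $\End_0(TM)\oplus TM$, let $P(K,X)$ be the
trace--free part of the pair
$$
(v,v)\mapsto(\nabla_vK)v-R(X,v)v,\qquad v\mapsto Kv+\nabla_vX .
$$
For $F=P(K,X)$, the integrand above is the derivative of $g(K\dot
c,Y)+g(X,Y')$, so $\tilde I\circ P=0$. We also have
\begin{equation}\label{PL}
P\big(-(\nabla X)_0,X\big)=(-LX,0).
\end{equation}
Subtracting $P(A,0)$ from $F$ removes its second component. Hence Theorems
\ref{2.4} and \ref{2.5} show that on smooth sections the kernel of $\tilde I$
is the range of $P$.

\begin{prop*}
If a smooth section $\Ga$ of $\cE$ satisfies $L^*\Ga=0$, then
$\|\Ga\|_{-2}\leq C\|I\Ga\|_0$.
\end{prop*}
\begin{proof}
The operator $\tilde I$ is a matrix weighted Radon transform for the double
fibration $N\leftarrow SM\to M$. So it is a Fourier integral operator, whose
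canonical relation $\Lambda$ is the conormal bundle of $SM\subset N\times M$
with the zero section removed. A point of $\Lambda$ is a triple $(x,v,\xi)$
with $0\neq\xi\perp v$. The projection $\Lambda\to T^*M\setminus0$ is a
submersion whose fibers are the spheres of unit vectors $v\perp\xi$. Since
$\Lambda$ is a canonical relation, the projection to $T^*N$ is then an
immersion.

Identify $T^*N$ with $TN$ using the Wronskian. Up to sign, the image of
$(x,v,\xi)$ becomes the Jacobi field $Y$ with $Y(0)=0$ and $Y'(0)=\xi$. Write
$\xi=\xi_1+\xi_4$ with $\xi_\lambda\in E_\lambda(v)$. In a parallel frame,
$$
Y(t)=\sin(t)\,\xi_1+\tfrac12\sin(2t)\,\xi_4 .
$$
This field has a zero in $(0,\pi)$ if and only if $\xi_1=0$. Let
$\Lambda_1,\Lambda_4\subset\Lambda$ be the subsets on which $\xi\in E_1(v)$
and $\xi\in E_4(v)$, respectively. Then $\Lambda\to T^*N$ is injective on
$\Lambda\setminus\Lambda_4$, and the images of $\Lambda\setminus\Lambda_4$
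and $\Lambda_4$ are disjoint. The images of $\Lambda_1$ and $\Lambda_4$ are
closed cones in $T^*N\setminus0$.

Choose a pseudodifferential operator $Q$ of order zero on $N$ with scalar
principal symbol. We require it to be elliptic on the image of $\Lambda_1$
and to have microsupport disjoint from the image of $\Lambda_4$. Then
$Q\tilde I$ satisfies the Bolker condition on its microsupport. By the clean
composition theorem \cite[Theorem 25.2.3]{Ho}, as applied to Radon transforms
in \cite{Gu}, the operator $\mathcal N:=(Q\tilde I)^*Q\tilde I$ is
pseudodifferential of order $-1$. Its principal symbol at $\xi$ is the
integral, over the fiber of $\Lambda$, of the Hermitian square of the symbol
of $Q\tilde I$ against a positive density.

The values $Y(0)$ and $Y'(0)$ are arbitrary vectors in $v^\perp$. So if
$(\Ga,A)$ is in the kernel of this symbol, then $\Ga(v,v)$ and $Av$ are
multiples of $v$ for all unit vectors $v\perp\xi$ near $E_1(\xi/|\xi|)$. These
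are polynomial conditions, so they hold for all $v\perp\xi$. It follows that
$$
\Ga(v,v)=\al(v)v+\xi(v)Kv,\qquad Av=\lambda v+\xi(v)X
$$
for some $\al$, $K$, $\lambda$ and $X$. In other words, $(\Ga,A)$ lies in the
image of the symbol
$$
(K,X)\mapsto\big((\xi\odot K)_0,(\xi\otimes X)_0\big)
$$
of $P$. This symbol is injective, since $\xi(v)Kv=\al(v)v$ forces $K$ to be a
multiple of the identity and $\xi\otimes X$ has rank at most one.

Thus the system $(\mathcal N,P^*)$ has injective symbol. The operators $Q$
and $\tilde I^*$ are bounded on $L^2$, so a left parametrix gives
$$
\|F\|_{-1}\leq C\big(\|\tilde IF\|_0+\|F\|_{-2}\big)
\qquad\text{whenever } P^*F=0 .
$$
The last term can be omitted. Otherwise there would be $F_j\in\ker P^*$ with
$\|F_j\|_{-1}=1$ and $\|\tilde IF_j\|_0\to0$. By Rellich's lemma and the
estimate, a subsequence would converge in $H^{-1}$ to some $F\neq0$ with
$\tilde IF=0$ and $P^*F=0$. By ellipticity $F$ would be smooth. Then $F$
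would lie in the range of $P$ and in the kernel of $P^*$, so $F=0$.

Finally, decompose $(\Ga,0)=(\Ga',A')+P(K,X)$ with $P^*(\Ga',A')=0$. Then
$\|(\Ga',A')\|_{-1}\leq C\|I\Ga\|_0$. The second component gives
$K=-A'-(\nabla X)_0$. By \eqref{PL}, $\Ga+LX$ is the sum of $\Ga'$ and a
first order operator applied to $A'$. Hence $\|\Ga+LX\|_{-2}\leq
C\|I\Ga\|_0$. The orthogonal projection onto $\ker L^*$ is pseudodifferential
of order zero and maps $\Ga+LX$ to $\Ga$, which completes the proof.
\end{proof}

\subsection{Local rigidity}\label{3.2}
To see that the geodesics of a nearby Zoll structure close up after one turn,
we use the following consequence of Fuller's index theory \cite{Fu}. Suppose
that a vector field generates a free circle action of period $\pi$ on a closed
manifold, and that the orbit space has non--zero Euler characteristic. Then
every sufficiently $C^1$--close vector field has a closed orbit with period
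close to $\pi$. This applies to $\cX$, because $N$ is the quotient of $G$ by
the centralizer of a circle, and hence $\chi(N)>0$.

\begin{thm*}
Let $M$ be $\C P^n$ or $\mathbb HP^n$ with $n\geq2$, or $\mathbb OP^2$. There
are $r\in\mathbb N$ and $\epsilon>0$ with the following property. If $\Ga$ is
a smooth section of $\cE$ with $\|\Ga\|_{C^r}<\epsilon$ and $\nabla+\Ga$ is
Zoll, then there is a diffeomorphism of $M$ which maps the unparametrized
geodesics of $\nabla$ to those of $\nabla+\Ga$.
\end{thm*}
\begin{proof}
Fix an integer $l>m/2+1$, and put $s:=2l+2$ and $r:=s+2$.

We first arrange that $L^*\Ga=0$. For a small vector field $X$, let
$\varphi_X(x):=\exp_xX(x)$, and consider
$$
(X,\Ga)\mapsto L^*\big(\varphi_X^*(\nabla+\Ga)-\nabla\big)_0 .
$$
Near the origin, this is a $C^1$--map from $C^{s+2,1/2}\times C^{r}$ to
$C^{s-2,1/2}$, with values in $(\ker L)^\perp$. Its derivative in $X$ at the
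origin is the elliptic operator $L^*L$, which is invertible on $(\ker
L)^\perp$. By the implicit function theorem, the map has a small zero $X$ for
each small $\Ga$, and $X$ is smooth by elliptic regularity. After pulling back
by $\varphi_X$ and taking the trace--free part, we may thus assume that
$L^*\Ga=0$ and that $\|\Ga\|_{C^s}$ is as small as we wish. We will show that
then $\Ga=0$.

Parametrized by $g$--arclength, the geodesics of $\nabla+\Ga$ satisfy
$\nabla_{\dot c}\dot c=-\Ga(\dot c,\dot c)^\perp$. Their lifts are the orbits
of a vector field on $SM$ which is $C^1$--close to $\cX$. For times up to
$2\pi$, these orbits stay within distance $C\|\Ga\|_{C^0}$ of the orbits of
$\cX$ with the same initial points. Let $\ell(v)$ be the minimal period of the
orbit through $v$. The Zoll condition makes $\ell$ a continuous function on
$SM$. Closed orbits cannot be very short, so any value of $\ell$ below $2\pi$
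is within $C\|\Ga\|_{C^0}$ of $\pi$ or of $2\pi$. By Fuller's theorem, some
value is close to $\pi$. Since $SM$ is connected, we conclude that
$|\ell-\pi|\leq C\|\Ga\|_{C^0}$ everywhere.

Let $\eta$ be a Killing field of $g$. Along a geodesic $c$ of $\nabla+\Ga$,
the function $g(\eta,\dot c)$ has derivative $-g(\eta,\Ga(\dot c,\dot
c)^\perp)$. Hence
$$
\int_0^{\ell}g\big(\eta,\Ga(\dot c,\dot c)^\perp\big)\,dt=0 .
$$
Replace $c$ by the $g$--geodesic with the same initial vector and $\ell$ by
$\pi$. This changes the integral by at most
$C|\eta|\,\|\Ga\|_{C^0}\|\Ga\|_{C^1}$, where $|\ |$ is a fixed norm on
Killing fields. Since $G$ is transitive on $N$, every normal Jacobi field is
the normal part of a Killing field of comparable norm. Therefore
$\|I\Ga\|_0\leq C\|\Ga\|_{C^1}^2$.

Combining this with Proposition \ref{3.1}, the Sobolev embedding theorem and
interpolation, we obtain
$$
\|\Ga\|_{-2}\leq C\|\Ga\|_{C^1}^2\leq C\|\Ga\|_l^2
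\leq C\|\Ga\|_{-2}\,\|\Ga\|_{2l+2}.
$$
As $\|\Ga\|_{2l+2}\leq C\|\Ga\|_{C^s}$ is small, this forces $\Ga=0$.
\end{proof}

\subsection{Deformations of arbitrary length}\label{3.3}
A limit of pullbacks of one structure need not be a pullback, since the
diffeomorphisms may diverge. In our situation this does not happen, because
the symmetric metric can be read off from the curvature of its projective
structure.

\begin{thm*}
Let $M$ be $\C P^n$ or $\mathbb HP^n$ with $n\geq2$, or $\mathbb OP^2$. Then
the standard structures form an open and closed subset of the space of Zoll
projective structures on $M$. In particular, if one member of a connected
family of Zoll projective structures is standard, then all of them are.
\end{thm*}
\begin{proof}
Openness follows from Theorem \ref{3.2}. To prove closedness, let
$\nabla_j=\nabla+\Ga_j$, where the $\Ga_j$ are sections of $\cE$ converging to
$\Ga$ in $C^\infty$. Suppose that $\nabla_j$ has the same geodesics as a
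metric $g_j$ isometric to $g$.

For a torsion--free connection and $v\neq0$, consider the endomorphism of
$T_xM/\R v$ induced by the curvature operator $w\mapsto R(w,v)v$. A projective
change alters it by a multiple of the identity, so its trace--free part
$\Theta(v)$ is a projective invariant. For $g_j$, the endomorphism has the two
eigenvalues $g_j(v,v)$ and $4g_j(v,v)$, with fixed positive multiplicities.
Hence
$$
\operatorname{tr}\Theta_j(v)^2=c\,g_j(v,v)^2
$$
for a constant $c>0$. The left hand side can be computed from $\nabla_j$. So
the functions $g_j(v,v)^2$ converge in $C^\infty(SM)$, and the $g_j$ are
uniformly bounded.

Next we bound their determinants from below. Since $\Ga_j$ is trace--free,
$\nabla_j$ preserves $\vol_g$. Write $\vol_{g_j}=\rho_j^{-(m+1)}\vol_g$. The
Levi--Civita connection of $g_j$ is then the projective change of $\nabla_j$
by the one--form $-d\log\rho_j$. The transformation law for the Ricci tensor
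gives
$$
(m-1)\nabla_j\,d\rho_j
=\rho_j\big(\operatorname{Ric}(g_j)-\operatorname{Ric}(\nabla_j)\big).
$$
Since $\operatorname{Ric}(g_j)$ is a fixed multiple of $g_j$, the term in
brackets is uniformly bounded. Along a $\nabla_j$--geodesic with initial
vector in $SM$, the function $y=(\log\rho_j)'$ therefore satisfies $y'+y^2\leq
C$ on a fixed interval around $0$. It does not blow up in either direction, so
$|y(0)|$ is uniformly bounded. Hence $\sup\rho_j/\inf\rho_j$ is bounded. All
$g_j$ have the same volume, so the $\rho_j$ are bounded above and below by
positive constants.

It follows that the $g_j$ are uniformly positive definite. They thus converge
in $C^\infty$ to a metric $g_\infty$, which has the same geodesics as
$\nabla+\Ga$. Isometries $(M,g)\to(M,g_j)$ are uniformly bi--Lipschitz. A
subsequence converges to a distance preserving map $(M,g)\to(M,g_\infty)$,
which is a smooth isometry by the Myers--Steenrod theorem. So $\nabla+\Ga$ is
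standard.
\end{proof}

\end{document}
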